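\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{times}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\fr}{\frac}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Rr}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\vs}{\varsigma}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}

\title[]{Critical SQG in rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the critical dissipative SQG equation, with the square root of the Dirichlet Laplacian, in bounded planar open sets whose boundary has no regularity. For all square integrable data we construct global solutions which are smooth in the interior, with bounds independent of the set. If the complement is uniformly perfect, and in particular in every simply connected domain, these solutions are H\"older continuous up to the boundary at positive times. The size and the sign of the data are arbitrary.
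\end{abstract}
\maketitle

\section{Introduction}

The Surface Quasigeostrophic equation (SQG) describes the temperature at the boundary of a rapidly rotating stratified fluid (\cite{held}), and is a standard model for the formation of singularities (\cite{cmt}). With dissipation of order one, the maximum principle controls exactly the scale invariant norm of the solution. In the absence of boundaries, global regularity for this critical equation was proved in \cite{caf} and \cite{knv}, and later by nonlinear maximum principles in \cite{cv} and \cite{cvt}.

Let $\Omega\subset\Rr^2$ be a bounded open set, let $\Lambda$ be the square root of the Dirichlet Laplacian (with form domain $H^1_0(\Omega)$), and let $d(x)=\mathrm{dist}(x,\Rr^2\setminus\Omega)$. The critical SQG equation in $\Omega$ is
\be
\pa_t\theta+u\cdot\na\theta+\Lambda\theta=0,\qquad u=\na^\perp\psi,\qquad \psi=\Lambda^{-1}\theta .
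\label{sqg}
\ee
Its study was begun by Constantin and Ignatova. In \cite{ci} they proved a priori interior H\"older and Lipschitz bounds for smooth solutions in smooth domains, and left open the regularity at the boundary. Solutions with this interior regularity were constructed in \cite{ig}. Stokols and Vasseur \cite{sv} obtained weak solutions which are H\"older continuous up to the boundary in $C^{2,\beta}$ domains (see also \cite{ci2}). Constantin, Ignatova and Nguyen \cite{cin} proved global existence and uniqueness of regular solutions in smooth domains, and the forced equation is treated in \cite{al}. Local estimates for related drift-diffusion equations can be found in \cite{nnsw}.

In these works on \eqref{sqg}, the smoothness of $\pa\Omega$ ensures that $u$ is, up to logarithms, no larger than $\theta$. This fails in rough domains. At distance $r$ from the tip of a slit, $\psi$ is typically of size $r^{1/2}$ and $u$ of size $r^{-1/2}$, even when $\theta$ vanishes near the tip. The drift is then supercritical.

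In this paper we remove the smoothness of the boundary. The first result concerns the interior and makes no assumption on the set.

\begin{thm}\label{interior}
Let $\Omega\subset\Rr^2$ be any bounded open set and let $\theta_0\in L^2(\Omega)$. There exists
$\theta\in C([0,\infty);L^2(\Omega))\cap L^2(0,\infty;\mathcal D(\Lambda^{1/2}))$
with $\theta(0)=\theta_0$, such that in $\Omega\times(0,\infty)$ the functions $\theta,\psi$ are $C^\infty$ in $x$, $\theta$ is $C^1$ in $t$, and \eqref{sqg} holds pointwise, with $\Lambda\theta=-\Delta\psi$. It obeys
\be
\|\theta(t)\|_{L^\infty}\le M(t):=\min\left\{\|\theta_0\|_{L^\infty},\ Ct^{-1}\|\theta_0\|_{L^2}\right\}
\label{linfty}
\ee
with an absolute constant $C$, and
\be
|\na^k\theta(x,t)|\le C_k\left(\fr1t+\fr1{d(x)}+\fr{\|\theta_0\|_{L^2}}{d(x)^2}\right)^k,\qquad k\ge1,
\label{intb}
\ee
where $C_k$ depends only on $k$ and on an upper bound for $M(t)$. In particular $C_k$ does not depend on $\Omega$.
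\end{thm}

At the boundary some thickness of the complement is needed. Indeed, if $w_1$ is a first Dirichlet eigenfunction, with eigenvalue $\Upsilon^2$, then $e^{-\Upsilon t}w_1$ solves \eqref{sqg}, and it need not tend to zero at irregular boundary points. We use the classical condition for uniform H\"older decay of harmonic functions.

\begin{defi}\label{up}
The complement of $\Omega$ is \emph{uniformly perfect} with constant $\Gamma\ge1$ if, for every $z\notin\Omega$ and every $r>0$, there is $y\notin\Omega$ with $r\le|y-z|\le\Gamma r$.
\end{defi}

Every bounded simply connected domain satisfies this with $\Gamma=1$. The condition also holds for finitely connected domains without punctures, and for many infinitely connected ones, such as a disc with a self-similar Cantor set removed. Slits, cusps, fractal boundaries and arbitrarily narrow passages are all allowed. The main result is the following.

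\begin{thm}\label{main}
Let $\Omega\subset\Rr^2$ be a bounded open set with uniformly perfect complement and let $\theta_0\in L^2(\Omega)$. The solution of Theorem \ref{interior} can be chosen so that, for every $T>0$, there are $\alpha>0$ and $C$ with
\be
|\theta(x,t)|\le Cd(x)^\alpha\quad(x\in\Omega,\ t\ge T),\qquad \|\theta\|_{C^\alpha(\overline\Omega\times[T,\infty))}\le C .
\label{mainb}
\ee
The constants $\alpha$ and $C$ depend only on $\Gamma$, $\mathrm{diam}\,\Omega$, $T$ and $\|\theta_0\|_{L^2}$.
\end{thm}

\begin{rem}
In smooth domains \eqref{intb} and \eqref{mainb} hold for the solutions of \cite{cin} with data in $C_0^\infty(\Omega)$, with constants which do not involve the smoothness of the boundary. In rough domains we do not prove uniqueness, and the theorems concern limits of those solutions. We do not claim that \eqref{mainb} is uniform as $T\to0$, nor that uniform perfectness is necessary.
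\end{rem}

The proofs have four ingredients. The first is a local form of the nonlinear maximum principle of \cite{cv}, \cite{cvt}, \cite{ci}, applied in a frame which moves with the large part of the velocity. It gives Theorem \ref{interior}.

The second is the use of $\psi$ itself in barriers. The operator $\Lambda$ damps at the rate $\Lambda1\ge c/d$, a fact which is central in \cite{ci}. Because $u\cdot\na\psi=0$, a function of $\psi$ is not affected by the size of the drift. We have to control $\pa_t\psi$ instead, and in a ball of radius $R$ centered on $\pa\Omega$ we prove, up to a logarithm,
\[
|u|+|\pa_t\psi|\le C\,\fr{|\psi|+(1+B)R}{d}.
\]
Here $BR$ measures the \emph{smaller} of the two phases $\psi_+$, $\psi_-$ in the ball. Consequently, from one scale to the next, the bound on $\theta$ improves by a fraction of order $1/(1+B)$, up to the same logarithm.

The third ingredient controls $B$. We use an $L^2$ form of Caffarelli's parabolic version \cite{c93} of the Alt--Caffarelli--Friedman monotonicity formula \cite{acf}. As in \cite{cjk} there is a source, here $\Lambda\psi=\theta$. It is critical, so the product of the two phases may grow. However, its logarithm grows only at the rate $1/(1+B)$, which is the rate at which $\theta$ decays. This yields a first, weak, modulus of continuity at the boundary, and then removes the logarithm.

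The fourth ingredient treats the scales at which $\psi$ has essentially one sign. A second use of the monotonicity formula shows that there, on the set where $\psi$ is small, $\theta$ decays faster than the dominant phase grows. It follows that $B$ is bounded, and this is H\"older decay.

Section \ref{prelim} collects facts about the heat semigroup, and Section \ref{intsec} contains the interior bounds. Sections \ref{twosec}, \ref{dynsec} and \ref{barsec} contain the two-phase bounds, the bounds for $u$ and $\pa_t\psi$, and the barriers. They are combined in Section \ref{holsec}. The solutions are constructed in Section \ref{exsec}.

\section{Preliminaries}\label{prelim}

Until Section \ref{exsec}, $\Omega$ is a bounded open set with smooth boundary. By \cite[Theorem 1]{cin}, applied in each component, every $\theta_0\in C_0^\infty(\Omega)$ has a unique global solution, which belongs to $L^\infty(0,T;H^1_0\cap H^m)$ for some $m>5/2$ and all $T$. We denote by $\theta$ such a solution. It is continuous in time with values in $C^{1,a}(\overline\Omega)$ for some $a>0$. Functions on $\Omega$ are extended by zero, $f_\pm=\max(\pm f,0)$, and $D_t=\pa_t+u\cdot\na$. We have $\|\na\psi\|_{L^2}=\|\theta\|_{L^2}\le\|\theta_0\|_{L^2}$ and
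\be
D_t\psi=\pa_t\psi=-\theta-\Lambda^{-1}\na\cdot(u\theta).
\label{psieq}
\ee

Let $H_\tau=e^{\tau\Delta}$ be the Dirichlet heat semigroup, $H(\tau,x,y)$ its kernel, and $G_\tau$ the Gaussian kernel of the plane. We write $\Lambda_0$ for $\sqrt{-\Delta}$ in $\Rr^2$ and $\RR=\na^\perp\Lambda_0^{-1}$. We use the representations
\be
\Lambda^{-1}=\int_0^\infty\fr{H_\tau}{\sqrt{\pi\tau}}\,d\tau,\qquad
\Lambda f=\int_0^\infty\fr{f-H_\tau f}{\sqrt{4\pi}\,\tau^{3/2}}\,d\tau=\kappa f+\LL f,
\label{rep}
\ee
where $\kappa=\Lambda1>0$ and
\[
\LL f(x)=\mathrm{p.v.}\int_\Omega K(x,y)(f(x)-f(y))\,dy,\qquad K(x,y)=\int_0^\infty\fr{H(\tau,x,y)}{\sqrt{4\pi}\,\tau^{3/2}}\,d\tau .
\]
The maximum principle gives, with $d=d(x)$ and absolute constants,
\be
H\ge0,\qquad 0\le G_\tau(x-y)-H(\tau,x,y)\le C\min\{\tau^{-1},d^{-2}e^{-d^2/8\tau}\}.
\label{GH}
\ee
Consequently $0\le(2\pi)^{-1}|x-y|^{-3}-K\le Cd^{-3}$, and
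\be
\kappa\le\fr Cd,\qquad \Big|\mathrm{p.v.}\int_{|y-x|<d/4}K(x,y)(y-x)\,dy\Big|\le C .
\label{Kb}
\ee

At a point where $\theta$ equals $\|\theta\|_{L^\infty}$ we have $\theta-H_\tau\theta\ge0$ for all $\tau$, and $\theta-H_\tau\theta\ge\theta/2$ for $\sqrt\tau\ge\|\theta_0\|_{L^2}/\theta$. Thus $\Lambda\theta\ge c\theta^2/\|\theta_0\|_{L^2}$ there. The same applies to $-\theta$, and \eqref{linfty} follows, as in \cite{cc}.

We use three standard principles.

\smallskip
\noindent\emph{Comparison.} Let $F\ge0$ be continuous on $\overline\Omega\times[t_1,t_0]$, and let $E$ be relatively open in $\Omega\times(t_1,t_0]$. If $F\ge|\theta|$ outside $E$, and $F$ is regular with $(D_t+\Lambda)F\ge0$ in $E$, then $F\ge|\theta|$. Indeed, at a positive maximum of $\pm\theta-F$ the operator $D_t+\Lambda$ would be positive.

\smallskip
\noindent\emph{Harnack's inequality.} If $v\ge0$ is caloric in $B(y,8r)\times(\tau-r^2,\infty)$, then $v+r|\na v|+r^2|\pa_\tau v|\le Cv(y,\tau')$ on $B(y,7r)\times\{\tau\}$, whenever $\tau'-\tau$ is positive and comparable to $r^2$. A solution whose initial data vanish near $y$ is continued by zero to negative times.

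\smallskip
\noindent\emph{Supersolutions.} If $Z\ge0$ and $(\pa_\tau-\Delta)Z\ge0$ in $\Omega\times[0,\tau_1]$, then
\be
H_{\tau_1-\tau}Z(\tau)\le Z(\tau_1),\qquad\int_0^{\tau_1}H_{\tau_1-\tau}(\pa_\tau-\Delta)Z\,d\tau\le Z(\tau_1).
\label{super}
\ee

\begin{lemma}\label{local}
Let $B(x,\rho)\subset\Omega$, and let $0\le\chi\le1$ be smooth, supported in this ball, and equal to $1$ on $B(x,3\rho/4)$. Suppose that $e^{-z\Lambda}|\theta|\le M'$ on $B(x,\rho)$ for $0\le z\le\rho$, and let $P=\inf_c\fint_{B(x,\rho)}|\psi-c|$. Then on $B(x,\rho/2)$
\[
\psi=\Lambda_0^{-1}(\chi\theta)+\psi_1,\qquad\Lambda\theta=\Lambda_0(\chi\theta)-g,
\]
with $|\na^k\psi_1|\le C_k\rho^{-k}(P+M'\rho)$ for $k\ge1$ and $|\na^kg|\le C_kM'\rho^{-1-k}$ for $k\ge0$.
\end{lemma}
\begin{proof}
The function $V=e^{-z\Lambda}\psi-e^{-z\Lambda_0}\Lambda_0^{-1}(\chi\theta)$ is harmonic in $B(x,\rho)\times(0,\rho)$. Its derivative $\pa_zV$ is bounded by $2M'$, and vanishes at $z=0$ where $\chi=1$. So the even reflection of $V$ is harmonic there. For a suitable $c$ the average of $|V-c|$ is at most $C(P+M'\rho)$. The claims follow from interior estimates, because $\psi_1=V|_{z=0}$ and $g=-\pa_z^2V|_{z=0}$.
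\end{proof}

The rest of this section, and Sections \ref{twosec}--\ref{holsec}, concern the boundary. There we assume that $\mathrm{diam}\,\Omega\le1$, that the complement is uniformly perfect, and that $|\theta|\le M$ with $M\ge1$. Constants $c,C$ depend only on $\Gamma$ and $M$, unless stated otherwise.

By \cite{pom}, the logarithmic capacity of $\overline B(z,r)\setminus\Omega$ is at least $cr$ for $z\notin\Omega$. Therefore (\cite{anc}) the harmonic measure of $\pa B(z,\rho)$ in $\Omega\cap B(z,\rho)$, at the point $x$, is at most $C(|x-z|/\rho)^a$, with $a=a(\Gamma)>0$. Brownian motion stays in a ball of radius $\rho$ until time $\tau$ with probability at most $C\rho^2/\tau$. Taking $\rho^2=d\sqrt\tau$ we find $\delta=\delta(\Gamma)\in(0,1/4]$ such that
\be
H_\tau1\le C\Big(\fr d{\sqrt\tau}\Big)^{4\delta},\qquad |H_\tau f|\le C\min\Big\{1,\Big(\fr d{\sqrt\tau}\Big)^{2\delta}\Big\}(G_\tau*f^2)^{1/2},\qquad\kappa\ge\fr cd .
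\label{cdc}
\ee
The second bound follows from the first by the Schwarz inequality, and the third from \eqref{rep}. We fix
\[
\beta=1-\delta/2 .
\]
The function $w=\int_0^\infty\tau^{\delta/2-1}H_\tau1\,d\tau$ is a strong barrier in the sense of \cite{anc}:
\be
cd^\delta\le w\le Cd^\delta,\qquad-\Delta w=\beta\int_0^\infty\tau^{\delta/2-2}(1-H_\tau1)\,d\tau\ge\fr{cw}{d^2}.
\label{w}
\ee

We allow for some decay being already known. We assume that, at the times under consideration,
\be
|\theta|\le\vs(d),\quad\text{where $0<\vs\le M$, $\vs(s)$ is nondecreasing and $s^{-\delta/4}\vs(s)$ is nonincreasing.}
\label{vs}
\ee
The choice $\vs\equiv M$ is always possible, and constants do not depend on $\vs$. For $s>0$ we set
\[
S_s=H_{s^2}|\psi|,\qquad e_s=\vs(s)s^{1-\delta}d^\delta,\qquad r_s=\tfrac18\min\{d,s\}.
\]

\begin{lemma}\label{basic}
For $s,\tau>0$, $0\le s_1\le s$, $y\in\Omega$ and $r=r_s(y)$,
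\begin{gather}
H_\tau|\theta|\le C\min\{\vs(d),\ \vs(\sqrt\tau)(d/\sqrt\tau)^\delta\},\qquad H_\tau e_s\le Ce_s,\label{Hth}\\
|\psi-H_{s^2}\psi|\le C\min\{s,e_s\},\qquad H_{s_1^2}\psi_\pm\le H_{s^2}\psi_\pm+Ce_s,\label{appr}\\
\sup_{B(y,4r)}|\psi|+r\fint_{B(y,r)}|u|\le C(S_s+e_s)(y).\label{whit}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{cdc} and \eqref{vs}, $H_\tau|\theta|\le C\min\{1,(d/\sqrt\tau)^{2\delta}\}\vs(d+\sqrt\tau)$. Together with $H_\tau w\le w$ this gives \eqref{Hth}. Next,
\be
(1-H_{s^2})\Lambda^{-1}=\int_0^\infty k_s(\tau)H_\tau\,d\tau,\qquad k_s(\tau)=\fr1{\sqrt{\pi\tau}}-\fr{\one_{\tau>s^2}}{\sqrt{\pi(\tau-s^2)}},
\label{ks}
\ee
and $\int|k_s|\max\{\sqrt\tau/s,s/\sqrt\tau\}^\beta d\tau\le Cs$. This gives the first part of \eqref{appr}. It implies $\psi_\pm\le H_{s^2-s_1^2}\psi_\pm+Ce_s$, and we apply $H_{s_1^2}$ to obtain the second part. On $B(y,4r)$ we have, by \eqref{appr} and Harnack's inequality,
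\[
|\psi|\le S_r+Ce_r\le C(S_{2r}+e_r)(y)\le C(S_s+e_s)(y).
\]
Finally we use Lemma \ref{local} with $\rho=4r$ and the $L^2$ bound for $\RR$. By subordination and \eqref{Hth} we may take $M'=C\vs(d(y))$, and $r\vs(d)\le e_r$.
\end{proof}

\section{Interior bounds}\label{intsec}

In this section constants depend only on $M$.

\begin{prop}\label{intprop}
Let $B(x_0,\rho)\subset\Omega$ and $P\ge\rho$. Suppose that $|\theta|\le M$ in $\Omega$ and $\inf_c\fint_{B(x_0,\rho)}|\psi-c|\le P$ for $t_0-T\le t\le t_0$. Then $|\na^k\theta(x_0,t_0)|\le C_k(T^{-1}+P\rho^{-2})^k$ for all $k\ge1$.
\end{prop}
\begin{proof}
We may assume $M\ge1$. Let $r=c\min\{T,\rho^2/P\}$ and let $\phi_r$ be a standard mollifier. By Lemma \ref{local}, $|\phi_r*u|\le C(P/\rho+\log(\rho/r))$ on $B(x_0,\rho/4)$. If $c$ is small, the solution of $\dot X=(\phi_r*u)(X,t)$, $X(t_0)=x_0$, therefore stays in $B(x_0,\rho/8)$ for $t_0-r\le t\le t_0$. Let $B_j=B(0,j)$, take a cutoff $\chi$ supported in $B_4$ and equal to $1$ on $B_3$, and set
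\[
\Theta(x,t)=\chi(x)\,\theta(X(t_0+rt)+rx,\,t_0+rt).
\]
Lemma \ref{local}, used with the radii $\rho$ and $4r$, shows that
\be
\pa_t\Theta+U\cdot\na\Theta+\Lambda_0\Theta=g,\qquad U=\RR\Theta+v\qquad\text{in }B_2\times[-1,0],
\label{model}
\ee
where $g$, $\na v$ and all their spatial derivatives are bounded. Here we used $rP\le\rho^2$. The function $v$ is bounded too, because $\int\phi_1U=0$.

We bound a H\"older norm of $\Theta$ following \cite{cvt} and \cite{ci}. Let $\delta_h$ denote the finite difference, $f=\delta_h\Theta$, and $D=2f\Lambda_0f-\Lambda_0f^2=\fr1{2\pi}\int(f(x)-f(y))^2|x-y|^{-3}dy$. Cut off the kernels at a radius $\rho_1\ge4|h|$, and move $\delta_h$ onto the outer parts. This gives, with absolute constants,
\[
D\ge\fr{cf^2}{\rho_1}-\fr{CM|h||f|}{\rho_1^2},\qquad|\RR f|\le C\sqrt{\rho_1D}+\fr{CM|h|}{\rho_1}.
\]
Taking for $\rho_1$ a large multiple of $M|h|/|f|$ we obtain the bounds of \cite{cv}, \cite{cvt}, again with absolute constants:
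\be
D\ge\fr{c|f|^3}{M|h|},\qquad\fr{f^2|\RR f|}{|h|}\le CMD .
\label{nl}
\ee
Let $\zeta=(1+t)(1-|x|^2)$ and $0<\alpha\le1/4$. Let $Q^2>0$ be the maximum of $\zeta f^2|h|^{-2\alpha}$ over $|x|\le1$, $0<|h|\le1$, $-1\le t\le0$. It is attained because $\Theta$ is $C^1$. If it is attained at $|h|=1$, then $Q\le2M$. Otherwise we apply $\pa_t+U\cdot\na_x+\delta_hU\cdot\na_h$ at the maximum point, where the result is nonnegative. By \eqref{model},
\[
D\le\fr{2\alpha f^2|\delta_hU|}{|h|}+\fr{C(1+|U|)}\zeta-\Lambda_0f^2 .
\]
Maximality in $x$ gives $f^2(y)\le f^2(x)\zeta(x)/\zeta(y)$ for $|y-x|\le\zeta(x)/4$, whence $-\Lambda_0f^2\le C/\zeta$. Maximality in $h$ gives $|\delta_{h'}\Theta(x)|\le2M\min\{1,(|h'|/|h|)^\alpha\}$, whence $|U|\le C(\alpha^{-1}+\log(1/|h|))$. By \eqref{nl}, the first term on the right is at most $D/2+C$ if $\alpha$ is a small multiple of $1/M$. Thus $|f|^3/|h|\le C\zeta^{-1}\log(2/|h|)$, and $Q^3\le C|h|^{1-3\alpha}\log(2/|h|)\le C$.

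So $\Theta$, and therefore $U$, is bounded in $L^\infty_tC^\alpha_x$ on a smaller cylinder. Theorem 1.1 of \cite{sil} states that a solution of the linear equation in \eqref{model} which is bounded in the whole space, with $U,g\in L^\infty_tC^\alpha_x$ on a cylinder, is in $L^\infty_tC^{1,\alpha}_x$ on the half cylinder. The bound depends only on these norms and $\alpha$. We apply it to $\Theta$, and then repeatedly to difference quotients of localizations of $\Theta$. At each step $U$ is locally as regular as $\Theta$, and the terms produced by the localization are smooth. This gives $|\na^k\Theta(0,0)|\le C_k$.
\end{proof}

\section{Two-phase bounds}\label{twosec}

We fix $x_0\in\pa\Omega$ and a time $t_0$. In this section $\theta$ and $\psi$ are evaluated at $t_0$, and only the relation $\Lambda\psi=\theta$ is used. For a large number $N\ge8$ and integers $j\le k$ we set
\[
R_k=N^{-k},\qquad\|f\|_k=\fr1{R_k}\Big(\int f(y)^2G_{R_k^2}(y-x_0)\,dy\Big)^{1/2},\qquad T_{j,k}=H_{R_j^2-R_k^2}.
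\]
We also put $\omega_R(y)=\exp(C_*|y-x_0|^2/R^2)$, with a large absolute constant $C_*$, and $\omega_k=\omega_{R_k}$.

\begin{lemma}\label{acf}
Let $f\in L^2(\Omega)$ and $j<k$. If $N$ is large, then, with $C$ independent of $N$,
\begin{gather}
\|(T_{j,k}f)_+\|_k\,\|(T_{j,k}f)_-\|_k\le\|f_+\|_j\|f_-\|_j,\label{mono}\\
|H_\tau f|\le CR_j\|f\|_j(d/R_j)^\delta\omega_j^{1/2}\le CR_j\|f\|_j\,\omega_j\qquad(R_j^2/4\le\tau\le R_j^2),\label{pt}\\
\|T_{j,k}f\|_k\le C(R_j/R_k)^{1-\delta}\|f\|_j,\qquad\|e_{R_j}\|_k\le C\vs(R_j)(R_j/R_k)^{1-\delta},\qquad\|\omega_j\|_k\le C/R_k .\label{grow}
\end{gather}
\end{lemma}
\begin{proof}
Let $x_0=0$ and $R=R_j$. The inequality of Beckner, Kenig and Pipher (\cite[Section 12.2]{cs}; see also \cite{bj}) states that nonzero functions $v_1,v_2\in H^1(\Rr^2)$ with $v_1v_2=0$ satisfy
\[
\fr{\int|\na v_1|^2G_\tau}{\int v_1^2G_\tau}+\fr{\int|\na v_2|^2G_\tau}{\int v_2^2G_\tau}\ge\fr1\tau .
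\]
The functions $I_\pm(\tau)=\int(H_\tau f)_\pm^2G_{R^2-\tau}$ obey $I_\pm'=-2\int|\na(H_\tau f)_\pm|^2G_{R^2-\tau}$. Hence $I_+I_-/(R^2-\tau)^2$ is nonincreasing, which is \eqref{mono}.

For $R^2/4\le\tau\le R^2$ we have $G_\tau(y-z)\le4G_{R^2}(z)e^{|y||z|/2\tau}$. Using the Schwarz inequality twice,
\[
|H_\tau f(y)|^2\le4R^2\|f\|_j^2\int H(\tau,y,z)e^{|y||z|/2\tau}dz\le CR^2\|f\|_j^2(H_\tau1(y))^{1/2}e^{C|y|^2/R^2}.
\]
Now \eqref{cdc} and $d(y)\le|y|$ give \eqref{pt}. Integration against $G_{R_k^2}$ gives \eqref{grow}.
\end{proof}

The two phases of $\psi$ may cancel near $x_0$ while contributing separately to $\pa_t\psi$. We therefore measure them after a perturbation which detects this cancellation. For a small $\eta_0\in(0,1/2]$ and $k\le n$, let
\[
Q^\pm_{k,n}=\eta_0\sum_{j\le k}(R_n/R_j)^\beta\,T_{j,k}\psi_\mp,\qquad f^\pm_{k,n}=\pm\psi-Q^\pm_{k,n},\qquad b_k^\pm=\|(f^\pm_{k,k})_-\|_k .
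\]
Note that $f^\pm_{k,k}\le f^\pm_{k,n}\le\pm\psi$, so that $\|\psi_\mp\|_k\le b_k^\pm$. We set
\[
A_k=1+\max b_k^\pm,\qquad B_k=\min b_k^\pm,\qquad\Pi_k=b_k^+b_k^-,\qquad a_k=\|\psi\|_k\le2A_k .
\]
Because $|\psi|\le M$, we have $b_k^\pm\le C/R_k$, and so $A_k\le C$ for $k\le0$. Finally, let $g_k\le M$ be the least constant for which
\be
|\theta(y)|\le g_k\Big(1+\fr{|\psi(y)|}{(1+B_k)R_k}+\fr{|y-x_0|}{R_k}\Big)^\beta\qquad\text{in }\Omega .
\label{gk}
\ee

\begin{prop}\label{static}
The numbers $N$ and $\eta_0$ can be chosen, depending on $\Gamma$ and $M$, so that the following hold.

{\rm(i)} $1+b^\pm_{k+1}\le\fr14N^\beta(1+b^\pm_k)$, \ $A_k\le C(1+a_k+B_k)$, \ and
\be
a_l\le C(R_j/R_l)^{1-\delta}(a_j+\vs(R_j))\qquad(j\le l).
\label{agrow}
\ee

{\rm(ii)} With $\ell=(B_k+\vs(R_k))R_k$ we have, for all $s>0$,
\be
S_s\le C\max\{1,s/R_k\}^\beta(|\psi|+\ell\omega_k),
\label{H2}
\ee
and $\psi_\mp\le C\ell\omega_k$ if $B_k=b_k^\pm$.

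{\rm(iii)} For all $n\ge0$,
\be
\Pi_n\le C\Big(1+\sum_{0\le k<n}g_kA_k\Big).
\label{key}
\ee
\end{prop}
\begin{proof}
The roles of $\psi$ and $-\psi$ are symmetric. We write $f_{k,n}=f^+_{k,n}$, $Q_{k,n}=Q^+_{k,n}$ and $T=T_{k,k+1}$. For $k<n$ the semigroup property gives
\be
f_{k+1,n}=Tf_{k,n}+(\psi-T\psi)-\ep_{k+1}\psi_-,\qquad\ep_k=\eta_0(R_n/R_k)^\beta .
\label{rec}
\ee

(i) Take $n=k+1$ in \eqref{rec}, and use $\psi_-\le(f_{k+1,n})_-$, \eqref{appr} and \eqref{grow}. We obtain $b^+_{k+1}\le CN^{1-\delta}(1+b_k^+)$, with $C$ independent of $N$ and $\eta_0$. Since $\beta>1-\delta$, the first claim holds for large $N$, which also can be taken so that $A_k\le N^\beta/4$ for $k\le0$. We now fix $N$. The bound \eqref{agrow} follows from \eqref{appr} and \eqref{grow}. Suppose that $B_k=b_k^+$. Then $Q_{k,k}\le\psi+(f_{k,k})_-$ has norm at most $a_k+B_k$. By \eqref{appr} and \eqref{grow},
$Q^-_{k,k}-Q_{k,k}=\eta_0\sum_j(R_k/R_j)^\beta T_{j,k}\psi$
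has norm at most $C(1+a_k)$. Hence $b_k^-\le C(1+a_k+B_k)$.

(ii) Suppose that $B_k=b_k^+$. Apply $H_{R_k^2}$ to $Q_{k,k}\le\psi+(f_{k,k})_-$, and use \eqref{appr} and \eqref{pt}. For $j\le k$ we get
\[
\eta_0(R_k/R_j)^\beta H_{R_j^2}\psi_-\le|\psi|+C\ell\omega_k .
\]
Also $S_{R_j}\le\psi+Ce_{R_j}+2H_{R_j^2}\psi_-$ and $e_{R_j}\le C(R_j/R_k)^\beta\ell\omega_k$. This proves \eqref{H2} for $s=R_j$, and \eqref{appr} extends it to all $s$. Moreover $\psi_-\le H_{R_k^2}\psi_-+Ce_{R_k}\le C\ell\omega_k$ by \eqref{pt}.

(iii) It suffices to consider $n>0$ with $\Pi_n\ge1$ and $\Pi_n\ge\Pi_j$ for all $j\le n$. We may assume $b_n^-\ge b_n^+$, so that $b_n^-\ge\sqrt{\Pi_n}$. Let $\pi_k^\pm=\|(f_{k,n})_\pm\|_k$. Then $\pi_k^+\le b_k^-$, $\pi_k^-\le b_k^+$ and $\pi_n^-=b_n^+$.

We first show that $b_n^-\le2\pi_n^+$. For $j\le n$ let $\varphi_j$ be whichever of $\psi_\pm$ has the smaller norm $\|\cdot\|_j$, so that $\|\varphi_j\|_j\le\sqrt{\Pi_n}$. By \eqref{appr}, $T_{j,n}\psi_\pm\le\psi_\pm+T_{j,n}\varphi_j+Ce_{R_j}$. Summing in $j$ with \eqref{grow},
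\[
Q^\pm_{n,n}\le C\eta_0\psi_\mp+\eta_0\Xi,\qquad\Xi\ge0,\qquad\|\Xi\|_n\le C\sqrt{\Pi_n}\le Cb_n^-,
\]
with $C$ independent of $\eta_0$. Therefore $b_n^-\le(1+C\eta_0)\|\psi_+\|_n+C\eta_0b_n^-$ and $\|\psi_+\|_n\le\pi_n^++C\eta_0b_n^-$. The claim follows for small $\eta_0$, which we now fix. Thus $\Pi_n\le2\pi_n^+\pi_n^-$.

Next we estimate the error in \eqref{rec}. Jensen's inequality, \eqref{gk} and \eqref{H2} give
\[
H_\tau|\theta|\le Cg_k\max\Big\{1,\fr{\sqrt\tau}{R_k}\Big\}^\beta\Big(\omega_k+\fr{|\psi|}{(1+B_k)R_k}\Big),
\]
and then, by \eqref{ks},
\be
|\psi-T\psi|\le Cg_k\Big(R_k\omega_k+\fr{|\psi|}{1+B_k}\Big).
\label{err}
\ee
Where $f_{k+1,n}>0$ we have $|\psi|=\psi_+$, and $\|\psi_+\|_{k+1}\le C(1+b_k^-)$ by (i). Where $f_{k+1,n}<0<\psi$ we have
\[
\psi<Q_{k+1,k+1}=N^{-\beta}TQ_{k,k}\le\tfrac12\big(\psi+CR_k+T(f_{k,k})_-\big).
\]
So the restriction of $\psi$ to $\{f_{k+1,n}<0\}$ has norm $\|\cdot\|_{k+1}$ at most $C(1+b_k^+)$. From \eqref{rec} and \eqref{err},
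\[
\pi^+_{k+1}\le\|(Tf_{k,n})_+\|_{k+1}+Cg_k\fr{1+b_k^-}{1+B_k},\qquad
(1-\ep_{k+1})\pi^-_{k+1}\le\|(Tf_{k,n})_-\|_{k+1}+Cg_k\fr{1+b_k^+}{1+B_k}.
\]
The two norms on the right are at most $Cb_k^-$ and $Cb_k^+$ by \eqref{grow}, and their product is at most $\pi_k^+\pi_k^-$ by \eqref{mono}. Since $(1+b_k^+)(1+b_k^-)=(1+B_k)A_k$, we arrive at
\[
(1-\ep_{k+1})\,\pi^+_{k+1}\pi^-_{k+1}\le\pi_k^+\pi_k^-+Cg_kA_k .
\]
We iterate from $k=0$. The product of the factors $(1-\ep_k)^{-1}$ is bounded, and \eqref{key} follows.
\end{proof}

For a large constant $\lambda_*\ge\max\{8/\delta,\log N\}$ we define
\[
X_n=1+\sum_{0\le k<n}A_k,\qquad\lambda_n=\lambda_*+\log X_n,
\]
with $X_n=1$ for $n\le0$. For $n\ge0$, (i) gives $A_n\le\fr14N^\beta X_n$, and (iii) gives $(1+B_n)A_n\le2A_n+\Pi_n\le CX_n$. Thus, for $n\ge0$,
\be
\lambda_n\ge\log(n+1),\qquad0\le\lambda_{n+1}-\lambda_n\le\min\Big\{\beta\log N,\ \fr C{1+B_n}\Big\}.
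\label{lam}
\ee
If $j\le n$ and $|y-x_0|\le R_j$, then $|\psi(y)|\le S_{R_j}(y)+CR_j\le CR_jX_n$ by \eqref{pt}. Choosing the largest such $j$, and $\lambda_*$ large, we have
\be
|\psi(y)|\le e^{\lambda_n}(R_n+|y-x_0|)\qquad\text{in }\Omega .
\label{H1}
\ee

\section{Bounds for $u$ and $\pa_t\psi$}\label{dynsec}

We estimate the last term of \eqref{psieq} in terms of
\[
W_s(y)=\fr1{r_s(y)}\fint_{B(y,r_s(y))}|u\theta|,\qquad J_s=\int_0^{8s^2}H_\tau W_s\,d\tau,\qquad\Sigma_s=\sum_{j\ge0}\fr{J_{2^js}}{2^js}.
\]
The function $r_s$ is $\fr18$-Lipschitz, so $\int_\Omega\varphi\le C\int_\Omega\big(\fint_{B(y,r_s(y))}\varphi\big)dy$ for $\varphi\ge0$. For $\tau\ge s^2$, Harnack's inequality gives $|\na H(\tau,x,\cdot)|\le Cr^{-1}H(\tau+r^2,x,y)$ on $B(y,r)$, where $r=r_s(y)$. Therefore
\be
\int_{s^2}^{4s^2}\!\!\int_\Omega|\na_yH(\tau,x,y)||u\theta|(y)\,dy\,d\tau\le C\int_{s^2}^{5s^2}H_\tau W_s(x)\,d\tau .
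\label{dyad}
\ee
Let $\psi^s=s^{-2}\int_{s^2}^{2s^2}H_\tau\psi\,d\tau$. The operator which maps $\theta$ to $\psi^s$ has the form $\int k(\tau)H_\tau d\tau$ with $0\le k\le C\tau^{-1/2}\one_{\tau\ge s^2}$. So \eqref{psieq}, \eqref{dyad} and Lemma \ref{basic} give
\be
|\psi-\psi^s|\le Ce_s,\qquad|\pa_t\psi^s|+H_{s^2}|\pa_t\psi^s|\le C\vs(d)+C\Sigma_s .
\label{psis}
\ee
The next lemma bounds $J_s(x)$ essentially by the heat average of $|\psi|$ at $x$ itself. Larger values of $\psi$ nearby, for instance beyond a narrow passage, enter only through a small power.

\begin{lemma}\label{Jlem}
Let $x\in\Omega$, $s>0$, $0<\ep\le1/2$ and $\Psi\ge M(s+d(x))$. Suppose that $|\theta(y)|\le\mu e^{\ep|y-x|/8s}$ and $|\psi(y)|\le\Psi(1+|y-x|/s)$ in $\Omega$. Then, at the point $x$,
\be
J_s\le\fr{C\mu}\ep\,(S_{3s}+e_s)^{1-\ep}\,\Psi^\ep\,(d/s)^{\delta\ep/2}.
\label{Jb}
\ee
\end{lemma}
\begin{proof}
For $0\le\tau\le8s^2$ consider the positive supersolutions of the heat equation
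\[
\tilde w=s^{-\delta}w,\qquad V=H_{s^2+\tau}|\psi|+\vs(s)s\tilde w,\qquad Q=e^{\tau/s^2}\sum_{i=1}^2\cosh\fr{y_i-x_i}s ,
\]
and their weighted geometric mean $Z=V^{1-\ep}\tilde w^{\ep/2}Q^{\ep/2}$. By concavity and \eqref{w},
\[
(\pa_\tau-\Delta)Z\ge\fr\ep2\,Z\,\fr{-\Delta w}w\ge\fr{c\ep Z}{d^2}.
\]
We have $Q^{1/4}\ge ce^{|y-x|/6s}$. So the hypotheses and \eqref{cdc} give $V\le C\Psi\tilde w^{1/2}Q^{1/4}$, and $|\theta|\le C\mu Q(y,\tau)^{\ep/4}$ on $B(y,r_s(y))$. By \eqref{whit} and \eqref{appr} it follows that, for each $\tau$,
\[
W_s\le C\mu Q^{\ep/4}(d^{-2}+s^{-2})V\le C\mu\Psi^\ep(d^{-2}+s^{-2})Z(\tau).
\]
Apply $H_{8s^2-\tau}$, integrate in $\tau$, and use \eqref{super}. We obtain $J_s(x)\le C\mu\ep^{-1}\Psi^\ep Z(x,8s^2)$, which is \eqref{Jb}.
\end{proof}

We fix $p=32/\delta$. For $k\ge0$ with $2R_k\le t_0$ we define
\be
\mu_k=\max\Big\{\lambda_k^{-2},\ \sup\big\{|\theta(x,t)|:\ |x-x_0|\le\lambda_k^pR_k,\ t_0-2R_k\le t\le t_0\big\}\Big\}\le M .
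\label{mu}
\ee

\begin{prop}\label{dyn}
Let $R=R_k$, $\lambda=\lambda_k$, $\omega=\omega_k$, and let \eqref{vs} hold on $[t_0-2R,t_0]$. Then
\be
|\psi(y,t)|\le Ce^\lambda(R+|y-x_0|)\qquad(y\in\Omega,\ t_0-2R\le t\le t_0).
\label{crude}
\ee
Let moreover $\nu\ge\mu_k\lambda$ and $\ell\ge(B_k+\vs(R)+\nu)R$. There is $c_1\in(0,1)$ such that, for $0\le t_0-t\le c_1R/(1+\nu)$,
\be
|\psi(\cdot,t)-\psi(\cdot,t_0)|\le\tfrac12|\psi(\cdot,t_0)|+C\ell\omega\qquad\text{in }\Omega .
\label{slow}
\ee
At these times and at points $x$ with $|x-x_0|\le R$, writing $\sigma=|\psi(x,t)|+\ell$ and $d=d(x)$, we have
\begin{gather}
S_s\le C\max\{1,s/R\}^\beta\sigma\quad(s>0),\label{Ss}\\
\sup_{B(x,d/4)}|u|+\int_{|y-x|>d/4}K(x,y)|\psi(y)|\,dy\le\fr{C\sigma}d,\qquad|\pa_t\psi+\theta|\le\fr{C\nu\sigma}d .\label{ub}
\end{gather}
\end{prop}
\begin{proof}
We write $\mu=\mu_k$, and note that $\ell\ge R/\lambda$.

\emph{Step 1: the bound \eqref{crude}.} Let $Y(t)=M+\sup_y|\psi(y,t)|/(R+|y-x_0|)$. Given $y$, put $s=R+|y-x_0|$. For $s'\ge s$, Lemma \ref{Jlem} at $y$, with $\ep=1/2$ and $\Psi=CYs'$, gives $J_{s'}(y)\le CYs'(s/s')^{\delta/4}$. So $|\pa_t\psi^s(y)|\le CY$ by \eqref{psis}, and
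\[
Y(t)\le Y(t_0)+C+\fr CR\int_t^{t_0}Y .
\]
Gr\"onwall's inequality and \eqref{H1} give \eqref{crude}.

\emph{Step 2: the bounds \eqref{slow} and \eqref{Ss}.} For $|x-x_0|\ge\lambda R$, \eqref{slow} follows from \eqref{crude}. Let $|x-x_0|\le\lambda R$ and $\ep=1/\lambda\le\delta/8$. For all $s>0$ and $y\in\Omega$,
\[
|\theta(y,t)|\le C\mu\max\{1,s/R\}^{\delta/8}e^{\ep|y-x|/8s}.
\]
Indeed, if $s\ge\lambda^{p/2}R$, then $\mu(s/R)^{\delta/8}\ge\mu\lambda^2\ge1$. If $s\le\lambda^{p/2}R$ and $|y-x_0|\ge\lambda^pR$, then the exponential exceeds $c\lambda^2$. In the remaining case we use \eqref{mu}.

Put $\sigma_0=|\psi(x,t_0)|+\ell\omega(x)$, and now let $Y(t)=1+\sigma_0^{-1}\sup_{s\ge R}(R/s)^\beta S_s(x,t)$. By \eqref{H2}, $Y(t_0)\le C$. Also $e_s(x)\le C(s/R)^\beta\ell\omega(x)$ for $s\ge R$. We apply Lemma \ref{Jlem} with $\Psi=Ce^\lambda(s+R+|x-x_0|)$. For $s\ge R$ we have $\Psi^\ep\le C(\ell s/R)^\ep$ and $(d/s)^\ep\le C$. Hence
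\be
J_s(x)\le C\nu Y\sigma_0(s/R)^{1-\delta/4},\qquad\Sigma_s(x)\le C\nu Y\sigma_0/R\qquad(s\ge R).
\label{Jlarge}
\ee
By \eqref{psis} and \eqref{Hth},
\[
S_s(x,t)\le S_s(x,t_0)+Ce_s(x)+\int_t^{t_0}H_{s^2}|\pa_t\psi^s|(x)\,dt',
\]
and $R\vs(d(x))\le C\ell\omega(x)$. So $Y(t)\le C+C\nu R^{-1}\int_t^{t_0}Y$, and $Y\le C$ for $t_0-t\le R/(1+\nu)$. Using \eqref{psis} with $s=R$ once more,
\[
|\psi(x,t)-\psi(x,t_0)|\le C\ell\omega(x)+C\nu\sigma_0(t_0-t)/R .
\]
This is \eqref{slow} if $c_1$ is small.

From now on $|x-x_0|\le R$. Then \eqref{slow} gives $\sigma_0\le C\sigma$, and \eqref{Ss} follows, with the help of \eqref{appr} when $s\le R$. For $d\le s\le R$, Lemma \ref{Jlem} with $\Psi=Ce^\lambda R$ gives $J_s(x)\le C\nu\sigma$. Together with \eqref{Jlarge},
\be
\Sigma_d(x)\le C\nu\sigma/d .
\label{Sigd}
\ee

\emph{Step 3: contributions of points near $x$.} By \eqref{crude} and Proposition \ref{intprop}, $|\na\theta|\le Ce^\lambda R/d^2$ on $B(x,d/2)$. Let $r=e^{-2\lambda}d^2/R$ and $L=\log(d/r)=2\lambda+\log(R/d)$. For $f$ supported in $B(x,d)$ we use the norm $\|f\|_*=\|f\|_{L^\infty}+r^{1/2}[f]_{C^{1/2}}$. The Riesz transforms of the plane increase it by at most a factor $CL$. Since $|\theta|+r|\na\theta|\le C\mu$ on $B(x,d/2)$, Lemma \ref{local} and \eqref{whit} show that the same norm of $u$, taken on $B(x,d/4)$, is at most
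\[
U=C(P/d+\mu L),\qquad P=(S_d+e_d)(x).
\]
We have $P\le C\sigma$ by \eqref{Ss}, and $P\le C(S_R+e_R)(x)\le Ce^\lambda R(d/R)^\delta$ by \eqref{appr}, \eqref{cdc} and \eqref{crude}. We use the first bound if $R/d\le e^{4\lambda/\delta}$ and the second otherwise, and find $PL\le C\lambda\sigma$. Also $d\mu L\le C\ell$ and $d\mu L^2\le C\lambda\ell$. Thus
\[
U\le C\sigma/d,\qquad UL\le C\lambda\sigma/d .
\]
This proves the bound on $u$. Let $\chi$ be a standard cutoff supported in $B(x,d/4)$ and equal to $1$ on $B(x,d/8)$. By \eqref{GH} and interior estimates, the $y$-gradients of the kernels of $\Lambda^{-1}$ and $\Lambda_0^{-1}$ differ by at most $Cd^{-2}$ on $B(x,d/4)$. Hence
\[
|\Lambda^{-1}\na\cdot(\chi u\theta)(x)|\le CL\|\chi u\theta\|_*\le C\mu UL\le C\nu\sigma/d .
\]

\emph{Step 4: contributions of the other points.} In the formula \eqref{rep} for $\Lambda^{-1}\na\cdot((1-\chi)u\theta)(x)$, the times $\tau\ge d^2$ contribute at most $C\Sigma_d(x)$, by \eqref{dyad}. Let $\tau\le d^2$, $\tau'\in[3d^2,4d^2]$, $r=r_d(y)$, and $y'\in B(y,r)\setminus B(x,d/8)$. We use Harnack's inequality in the second variable, then in the first, then in the second again:
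\[
r|\na_{y'}H(\tau,x,y')|\le CH(\tau+r^2,x,y')\le CH(\tau'-r^2,x,y')\le CH(\tau',x,y).
\]
Averaging in $\tau'$, we see that the times $\tau\le d^2$ contribute at most $CJ_d(x)/d$. With \eqref{Sigd} and \eqref{psieq}, this proves the bound on $\pa_t\psi+\theta$.

Finally, let $v=H_\tau(|\psi|\one_{|y-x|>d/4})$. For $\tau\ge d^2$ we have $v(x,\tau)\le S_{\sqrt\tau}(x)$. For $\tau\le d^2$, Harnack's inequality gives $|\pa_\tau v(x,\tau)|\le Cd^{-2}S_{2d}(x)$, and $v(x,0)=0$. By \eqref{Ss}, $\int_0^\infty\tau^{-3/2}v(x,\tau)\,d\tau\le C\sigma/d$. This is the remaining bound.
\end{proof}

\section{Barriers}\label{barsec}

Let $k_0\ge0$ be such that $2R_{k_0}\le t_0$, and let \eqref{vs} hold on $[t_0-2R_{k_0},t_0]$. We fix a smooth function $0\le\zeta\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\fr12,\fr12]$. The first barrier gives decay at every scale.

\begin{prop}\label{bar1}
Let $\nu_k\ge\mu_k\lambda_k$ and $\nu_k\le\nu_{k+1}\le2\nu_k$ for $k\ge k_0$. Put
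\[
\ell_k=(M+B_k+\nu_k)R_k,\qquad\tau_k=\fr{c_1R_k}{1+\nu_k},\qquad
E_k=\{|\psi(x,t)|<\ell_k,\ |x-x_0|<R_k,\ t_0-\tau_k<t\le t_0\}.
\]
There is a constant $\ep\in(0,1/2]$ such that, for all $n\ge k_0$,
\be
|\theta|\le m_n:=M\prod_{k_0\le k<n}\Big(1-\fr{\ep R_k}{\ell_k}\Big)\qquad\text{in }E_n .
\label{mn}
\ee
\end{prop}
\begin{proof}
By Proposition \ref{static}(i), each of $\ell_k$, $R_k$, $\tau_k$ decreases by a factor of at least $4$ at each step. Let
\[
\zeta_k=\zeta\Big(\fr\psi{\ell_k}\Big)\zeta\Big(\fr{|x-x_0|}{R_k}\Big)\zeta\Big(\fr{t-t_0}{\tau_k}\Big),\qquad
F=M-\sum_{k=k_0}^{n_*}(m_k-m_{k+1})\zeta_k ,
\]
with $n_*$ arbitrary. Then $\zeta_k=1$ on $E_{k+1}$. So $F\le m_n$ on $E_n$ for $n\le n_*$, while $F=M$ outside $E_{k_0}$. It suffices to show that $(D_t+\Lambda)F\ge0$ in $E_{k_0}$.

Let $(x,t)\in E_{k_0}$, and let $n\le n_*$ be the largest index with $(x,t)\in E_n$. Then $F(x,t)\ge m_{n+1}\ge m_n/2$. We use \eqref{ub} at the scale $R_n$, where $\sigma\le2\ell_n$ and $d\le R_n$. Call \emph{near} the points with $|y-x|<d/4$, and \emph{far} the others.

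If $k>n$, then $\zeta_k$ has a minimum at $(x,t)$, so $(D_t+\LL)\zeta_k\le0$. If $k<n$, then $D_t\zeta_k=0$ and $\LL\zeta_k=\int K(1-\zeta_k(y))dy$. For near points, $1-\zeta_k(y)\le C|y-x|^2(R_k^{-2}+\ell_n^2d^{-2}\ell_k^{-2})$. For far points, $1-\zeta_k(y)\le\one_{|y-x|>R_k/4}+2|\psi(y)|/\ell_k$. Hence $\LL\zeta_k\le C4^{k-n}/d$.

Let $k=n$. Because $u\cdot\na\psi=0$,
\[
|D_t\zeta_n|\le C\Big(\fr{|\pa_t\psi|}{\ell_n}+\fr{|u|}{R_n}+\fr1{\tau_n}\Big)\le\fr{C\ell_n}{R_nd}.
\]
The far points contribute at most $C/d$ to $\LL\zeta_n$. For near points we expand $\zeta_n$ to second order as a function of $(\psi,x)$. The quadratic terms contribute at most $C/d$, and so does the term linear in $y-x$, by \eqref{Kb}. So does the term linear in $\psi$, because
\[
\mathrm{p.v.}\int_{\rm near}K(\psi(x)-\psi(y))\,dy=\theta-\kappa\psi-\int_{\rm far}K(\psi(x)-\psi(y))\,dy=O(\ell_n/d).
\]
Since $m_k-m_{k+1}=\ep m_kR_k/\ell_k$ and $m_k\le2^{n-k}m_n$, we conclude that
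\[
(D_t+\Lambda)F=\kappa F-\sum_k(m_k-m_{k+1})(D_t+\LL)\zeta_k\ge\fr{m_n}d\Big(c-C\ep\sum_{k\le n}2^{k-n}\Big).
\]
This is positive for small $\ep$.
\end{proof}

The second barrier gives faster decay at scales where $\psi$ has essentially one sign. For $\eta>0$ let
\[
\rho=(|x-x_0|^2+|t-t_0|^2)^{1/2},\qquad\Phi_R=1+\Big(\fr{|\psi|}{\eta R}\Big)^\beta+\Big(\fr\rho R\Big)^\beta .
\]

\begin{prop}\label{bar2}
There are an integer $i\ge1$ and $\eta,\eta'\in(0,1)$, depending on $\Gamma$ and $M$, with the following property. Let $k\ge k_0$,
\[
B_k+\vs(R_k)+\mu_k\lambda_k\le\eta',\qquad a_k\ge1,\qquad a_{k+i}\ge1 .
\]
If $|\theta|\le m\Phi_{R_k}$ in $\Omega\times[t_0-R_k,t_0]$, then $|\theta|\le\dfrac{m\,a_k}{2a_{k+i}}\,\Phi_{R_{k+i}}$ in the same set.
\end{prop}
\begin{proof}
Let $R=R_k$ and $q=N^{-i}$. We choose $q$ small, then $\eta$ small in terms of $q$, and then $\eta'$ small in terms of both. The constants $c,C$ below are independent of these three numbers. We assume $B_k=b_k^+$; otherwise $-\psi$ replaces $\psi$ in the barriers. We use Proposition \ref{dyn} with $\nu=\eta'$ and $\ell=2\eta'R$. Let
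\[
E=\{|\psi|<\eta R,\ \rho<c_2R,\ t\le t_0\},
\]
with a small constant $c_2\le c_1/2$. By \eqref{agrow},
\be
a_k/a_{k+i}\ge cq^{1-\delta}.
\label{ratio}
\ee
Outside $E$ we have $\Phi_R\le Cq^\beta\Phi_{qR}$, so the claim holds there if $q$ is small. It remains to consider $E$. By Proposition \ref{static}(ii), \eqref{slow} and \eqref{ub},
\be
\psi_-\le C\ell\omega_k\quad\text{for }t_0-c_2R\le t\le t_0,\qquad|u|\le C\eta R/d\quad\text{in }E .
\label{onesign}
\ee

\emph{Step 1: a barrier in $\psi$.} Let $\varphi=|\psi+q\eta R|$. On $B(x_0,R)$ we have $\psi+q\eta R\ge q\eta R/2$ and $|\psi|+\ell\le C\varphi$. So in $E$
\[
(D_t+\Lambda)\varphi=(\pa_t\psi+\theta)+\kappa q\eta R-2\int_{|y-x_0|\ge R}K(x,y)(\psi(y)+q\eta R)_-\,dy .
\]
Write $K$ as an integral in $\tau$, and use \eqref{onesign} and $H\le G_\tau$ for $\tau\le cR^2$, and \eqref{Ss} for $\tau\ge cR^2$. The last integral is then at most $C\varphi/R$. By concavity and \eqref{ub},
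\[
(D_t+\Lambda)\varphi^\beta\ge\beta\varphi^{\beta-1}(D_t+\Lambda)\varphi+(1-\beta)\kappa\varphi^\beta\ge\varphi^\beta\Big(\fr{c-C\eta'}d-\fr CR\Big)\ge0
\]
in $E$, if $c_2$ and $\eta'$ are small.

\emph{Step 2: a barrier in $\rho$.} Let $\chi=(1-\zeta(\rho/c_2R))(\rho/R)^\beta$. Its first derivatives are $O(R^{-1})$ and its second derivatives are $O(R^{-2})$. By \eqref{cdc} and $H\le G_\tau$ we have $\int_{|y-x|>d/4}K|y-x|\,dy\le C$. With \eqref{Kb} and \eqref{onesign} this gives $(D_t+\Lambda)\chi\ge-C/R-C\eta/d$ in $E$.

To compensate the first term, let $h=(1-H_{R^2})\Lambda^{-1}1\ge0$. If $c_2$ is small, $\Lambda h=1-H_{R^2}1\ge1/2$ in $E$. Interior estimates give $|\na^jH_\tau1|\le Cd^{-j}(d/\sqrt\tau)^\delta$. So, by \eqref{ks}, $|\na^jh|\le CR(d/R)^\delta d^{-j}$ for $j\le2$. Let $0\le\xi\le1$ be a standard cutoff, equal to $1$ for $d\le\sqrt\eta R$ and to $0$ for $d\ge2\sqrt\eta R$. Then $|\na^j(\xi h)|\le C\eta^{\delta/2}Rd^{-j}$, and therefore $|\Lambda(\xi h)|\le C\eta^{\delta/2}R/d$. In $E$ we also have $|u\cdot\na((1-\xi)h)|\le C\sqrt\eta R/d$. Because $\kappa\ge c/d$, for suitable constants $C_1,C_2$ the function
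\[
F=\Big(\fr\varphi{\eta R}\Big)^\beta+\chi+C_1\fr{(1-\xi)h}R+C_2\eta^{\delta/2}
\]
satisfies $(D_t+\Lambda)F\ge0$ in $E$. Outside $E$, for $t\ge t_0-c_2R$, we have $\Phi_R\le CF$. By comparison $|\theta|\le CmF$, and so
\be
|\theta|\le Cm\big(q^\beta\Phi_{qR}+\eta^{\delta/2}+h/R\big)\qquad\text{in }E .
\label{almost}
\ee

\emph{Step 3: $h$ is small where $\psi$ is small.} Let $(x,t)\in E$. In this step $\psi$ is evaluated at $t_0$. By \eqref{slow}, $|\psi(x)|\le C\eta R$. Let $l$ be the largest index in $[k,k+i]$ with $|x-x_0|\le R_l$, and put $z=R_l/qR$. Then $1\le z\le1/q$ and $z^\beta\le C\Phi_{qR}(x,t)$. By \eqref{agrow},
\be
a_l\ge cz^{\delta-1}a_{k+i}\ge cq,\qquad a_j\le Ca_k(R/R_j)^{1-\delta}\quad(j\ge k).
\label{al}
\ee
For $k<j<l$ we apply \eqref{mono} to $f=\psi-\sqrt\eta R\one_\Omega$. We have $\|f_+\|_j\le a_j$, and $\|f_-\|_j\le C\sqrt\eta R/R_j$ by \eqref{onesign}. By \eqref{appr}, \eqref{onesign} and \eqref{al},
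\[
\|(T_{j,l}f)_+\|_l\ge a_l-C\sqrt\eta/q\ge a_l/2
\]
if $\eta$ is small compared with $q^4$. Hence $\|(T_{j,l}f)_-\|_l\le C\sqrt\eta\,Ra_j/(R_ja_l)$. Now \eqref{appr} and \eqref{pt} give, at the point $x$,
\[
\sqrt\eta R\,H_{R_j^2}1=H_{R_j^2}\psi-H_{R_l^2}T_{j,l}f\le C\eta R+C\sqrt\eta R\,\fr{R_la_j}{R_ja_l}.
\]
By \eqref{ks}, $h\le\int_0^{R^2}(\pi\tau)^{-1/2}H_\tau1\,d\tau$, and $H_\tau1$ is nonincreasing in $\tau$. Therefore, using \eqref{al} and \eqref{ratio},
\[
h(x)\le CR_l+C\sum_{k<j<l}R_jH_{R_j^2}1(x)\le CR_l+C\sqrt\eta R+C\fr{a_k}{a_l}R_l\Big(\fr R{R_l}\Big)^{1-\delta}\le CR\Big(\sqrt\eta+\fr{a_k}{a_{k+i}}q^\delta z\Big).
\]
We have $z\le q^{-\delta/2}z^\beta$, and we may assume $\eta^{\delta/2}\le q$. Then \eqref{almost} and \eqref{ratio} give $|\theta|\le Cq^{\delta/2}m(a_k/a_{k+i})\Phi_{qR}$ in $E$. It remains to take $Cq^{\delta/2}\le1/2$.
\end{proof}

\section{SQG: H\"older bounds at the boundary}\label{holsec}

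\begin{thm}\label{apriori}
Let $\Omega$ be a smooth bounded open set with $\mathrm{diam}\,\Omega\le1$, whose complement is uniformly perfect with constant $\Gamma$. Let $\theta$ be a solution as in Section \ref{prelim}, with $|\theta|\le M$ for $t\ge0$. For every $T>0$ there are $\alpha>0$ and $C$, depending only on $\Gamma$, $M$ and $T$, such that $|\theta(x,t)|\le Cd(x)^\alpha$ for $t\ge T$.
\end{thm}
\begin{proof}
Constants may now depend on $T$, but never on $x_0$ or $t_0$. Let $k_0\ge0$ be the least integer with $4R_{k_0}\le T$. By \eqref{lam}, $\lambda_{k_0}\le C$. By \eqref{appr} and \eqref{cdc} with $s=1$, $|\psi|\le Cd^\delta$. So if $d(x)$ is small and $x_0$ is a boundary point nearest to $x$, then, for any admissible $\nu_k$,
\be
(x,t_0)\in E_n\quad\text{for some }n\ge c\log(1/d(x)).
\label{inE}
\ee

\emph{Step 1: continuity.} Let $t_0\ge T/2$, $\vs\equiv M$ and $\nu_k=M\lambda_k$. By \eqref{lam},
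\[
\fr{R_k}{\ell_k}\ge\fr c{(1+B_k)\lambda_k}\ge c\,\fr{\lambda_{k+1}-\lambda_k}{\lambda_k}\ge c\log\fr{\lambda_{k+1}}{\lambda_k}.
\]
Proposition \ref{bar1} gives $m_n\le C\lambda_n^{-\gamma}$ for some $\gamma\in(0,1)$. Since $\lambda_n\ge\log n$, \eqref{inE} shows that \eqref{vs} holds for $t\ge T/2$ with
\[
\vs(s)=\min\big\{M,\ C(\log\log(C'+1/s))^{-\gamma}\big\},
\]
where $C'$ is large. From now on $t_0\ge T$, and we use this $\vs$.

\emph{Step 2: removal of the logarithm.} Given $k$, let $j$ be the largest integer with $R_j\ge e^{(1+\delta/4)\lambda_k}R_k$. By \eqref{lam},
\[
\lambda_j\ge\lambda_k-\beta\log(R_j/R_k)\ge\tfrac\delta4\lambda_k-C .
\]
If $k$ is large, then $\lambda_k$ and $\lambda_j$ are large, and so $j\ge k_0$. Moreover, by \eqref{crude}, the cylinder in \eqref{mu} is then contained in $E_j$, provided $\nu_j\le C\lambda_j$. Thus
\be
\mu_k\le\max\{\lambda_k^{-2},m_j\}.
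\label{mum}
\ee
By Step 1, $\mu_k\le C\lambda_k^{-\gamma}$ for all $k\ge k_0$. So we may apply Proposition \ref{bar1} again, with $\nu_k=C\lambda_k^{1-\gamma}$. Now $R_k/\ell_k\ge c(\lambda_{k+1}^\gamma-\lambda_k^\gamma)$, so that $m_n\le C\exp(-c\lambda_n^\gamma)$. Using \eqref{mum} again we obtain
\be
\mu_k\lambda_k\le C/\lambda_k\le C/\log(k+2).
\label{nusmall}
\ee
We apply Proposition \ref{bar1} a third time, with $\nu_k$ constant. From now on $m_k$, $\ell_k$, $E_k$ refer to this choice. Then $\ell_k$ is comparable to $(1+B_k)R_k$, $\tau_k$ is comparable to $R_k$, and
\be
m_k-m_{k+1}\ge\fr{c\,m_k}{1+B_k}.
\label{dec}
\ee
Outside $E_j$, for $k_0\le j\le k$, we have $|\psi|/\ell_k+\rho/R_k\ge c4^{k-j}$. Also $m_j\le2^{k-j}m_k$ and $4^\beta\ge2$. Therefore
\be
|\theta|\le Cm_k\Big(1+\fr{|\psi|}{\ell_k}+\fr\rho{R_k}\Big)^\beta\qquad\text{in }\Omega\times[0,t_0].
\label{tail}
\ee
In particular $g_k\le Cm_k$ and $|\theta|\le Cm_k\Phi_{R_k}$.

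\emph{Step 3: $B_k$ is bounded.} Let $Y_n=1+\sum_{0\le k<n}g_kA_k$. By \eqref{key}, $B_n^2\le\Pi_n\le CY_n$. By Step 1 and \eqref{nusmall} there is a constant $k_1\ge k_0$ such that $\vs(R_k)+\mu_k\lambda_k\le\eta'/2$ for $k\ge k_1$. Note that $A_{k_1}+Y_{k_1}\le C$. Consider the indices $k_1,k_1+i,k_1+2i,\dots$. Call such an index $k$ \emph{pure} if $k>k_1$, $B_k\le\eta'/2$ and $a_k\ge1$, and \emph{mixed} otherwise. For mixed $k$,
\be
(1+B_k)A_k\le CY_k .
\label{mixed}
\ee
Indeed, if $B_k>\eta'/2$, the left side is at most $C\Pi_k$. Otherwise $k=k_1$ or $a_k<1$, and then $A_k\le C$ by Proposition \ref{static}(i).

Let $k<k'$ be consecutive mixed indices, with $k'=\infty$ if $k$ is the last one. By \eqref{tail} and Proposition \ref{static}(i), the terms $g_jA_j$ with $k\le j<k+i$ add up to at most $Cm_kA_k$. The indices $l=k+i,k+2i,\dots$ below $k'$ are pure. We start from \eqref{tail} at $l=k+i$, where $a_{k+i}\le CA_k$, and apply Proposition \ref{bar2} repeatedly. For each of these $l$ we obtain
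\[
|\theta|\le\tilde m_l\Phi_{R_l}\quad\text{in }\Omega\times[t_0-R_l,t_0],\qquad\tilde m_la_l\le C2^{-(l-k)/i}m_kA_k .
\]
For $l\le j<l+i$ we have $B_j\le C$, hence $g_j\le C\tilde m_l$, and also $A_j\le CA_l\le Ca_l$. Summing the geometric series, and using \eqref{mixed} and \eqref{dec},
\[
Y_{k'}-Y_k\le Cm_kA_k\le C\,\fr{m_k}{1+B_k}\,Y_k\le C(m_k-m_{k+1})Y_k .
\]
The differences $m_k-m_{k+1}$ add up to at most $M$. So $Y_n\le C$, and $B_n\le C$, for all $n$.

Now \eqref{dec} gives $m_n\le Ce^{-cn}$, and the theorem follows from \eqref{mn} and \eqref{inE}.
\end{proof}

\section{Construction of solutions}\label{exsec}

Now $\Omega$ is an arbitrary bounded open set.

\begin{proof}[Proof of Theorem \ref{interior}]
Let $\ep_n=3^{-n}$. By Sard's theorem, applied to a mollification of $d$, there is a smooth open set $\Omega_n$ with $\{d>2\ep_n\}\subset\Omega_n\subset\{d>\ep_n\}$. We add to $\Omega_n$ the components of its complement which do not meet $\Rr^2\setminus\Omega$. This preserves the inclusions, because a point with $d\le\ep_n$ is joined to $\Rr^2\setminus\Omega$ by a segment in $\{d\le\ep_n\}$. Every component of $\Rr^2\setminus\Omega_n$ then contains a disc of radius $\ep_n$. The sets $\Omega_n$ increase to $\Omega$, so their heat kernels increase to that of $\Omega$.

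Truncating and mollifying, we find $\theta_{0,n}\in C_0^\infty(\Omega_n)$ which converge to $\theta_0$ in $L^2$, and whose $L^2$ and $L^\infty$ norms do not exceed those of $\theta_0$. Let $\theta_n,\psi_n$ be the corresponding solutions in $\Omega_n$. They obey \eqref{linfty}. By the Poincar\'e inequality, the mean oscillation of $\psi_n$ on any disc is at most $C\|\na\psi_n\|_{L^2}\le C\|\theta_0\|_{L^2}$. Proposition \ref{intprop}, with $T=t/2$, therefore gives \eqref{intb} for $\theta_n$, with $d$ replaced by the distance to $\pa\Omega_n$. Lemma \ref{local} and the equation bound all spatial derivatives of $\psi_n$ and $\pa_t\theta_n$, locally uniformly in $\Omega\times(0,\infty)$.

Along a subsequence, $\theta_n$ converges to some $\theta$ locally uniformly, with all spatial derivatives, and \eqref{linfty} and \eqref{intb} pass to the limit. By \eqref{rep} and dominated convergence, $\psi_n\to\psi=\Lambda^{-1}\theta$ and $\psi$ is continuous in $t$. Both statements hold locally with all spatial derivatives. The equation $\pa_t\theta_n+\na^\perp\psi_n\cdot\na\theta_n=\Delta\psi_n$ thus passes to the limit, and $\theta$ is $C^1$ in time.

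By bounded convergence, $\theta_n(t)\to\theta(t)$ in $L^2$ for $t>0$, and $\theta\in C((0,\infty);L^2)$. The energy equality for $\theta_n$, the formula $\|\Lambda^{1/2}f\|_{L^2}^2=(4\pi)^{-1/2}\int_0^\infty\tau^{-3/2}\langle f-H_\tau f,f\rangle\,d\tau$ and Fatou's lemma give
\[
\|\theta(t)\|_{L^2}^2+2\int_0^t\|\Lambda^{1/2}\theta\|_{L^2}^2\,dt'\le\|\theta_0\|_{L^2}^2 .
\]
For $\phi\in C_0^\infty(\Omega)$ and large $n$, the derivative $\fr d{dt}\int\theta_n\phi=\int(\theta_n\na^\perp\psi_n-\na\psi_n)\cdot\na\phi$ is bounded uniformly in $n$ and $t$. So $\theta(t)\to\theta_0$ weakly as $t\to0$, and strongly by the energy inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Dilating $x$ and $t$ by the same factor, we may assume $\mathrm{diam}\,\Omega\le1$. The complement of $\Omega_n$ is uniformly perfect with constant $9\Gamma$. Indeed, let $z\notin\Omega_n$. If $r\le\ep_n/2$, the circle $|y-z|=r$ meets the component of $\Rr^2\setminus\Omega_n$ containing $z$. If $r\ge\ep_n/2$, there are $z'\notin\Omega$ with $|z-z'|\le4r$ and $y\notin\Omega$ with $5r\le|y-z'|\le5\Gamma r$, and then $r\le|y-z|\le9\Gamma r$.

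We apply Theorem \ref{apriori} to $\theta_n$, starting at time $T/2$, with $M=1+C\|\theta_0\|_{L^2}/T$. In the limit we get $|\theta|\le Cd^\alpha$ for $t\ge T$. By \eqref{intb}, Lemma \ref{local} and the equation, $|\na\theta|+|\pa_t\theta|\le Cd^{-4}$ for $t\ge T$. Consider two points of $\overline\Omega\times[T,\infty)$ at a small distance $r$. If $d\le r^{1/5}$ at one of them, the values of $\theta$ differ by at most $Cr^{\alpha/5}$. Otherwise they differ by at most $Cr^{1/5}$. This proves \eqref{mainb}, with a smaller $\alpha$.
\end{proof}

\end{document}
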